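\documentclass[12pt, reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Pro}{Proposition}
\newtheorem{Cor}{Corollary}
\numberwithin{equation}{section}

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\eqr}[1]{(\ref{#1})}

\title[Nodal sets]{Nodal sets of eigenfunctions for H\"older metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq 3$ and let $u$ be an eigenfunction, that is, a nonzero weak solution of
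\begin{equation}
 \Delta u=-\lambda\,u\, .
\end{equation}
Yau conjectured in \cite{Y} that the \emph{nodal set} $\{u=0\}$ has $(n-1)$-dimensional Hausdorff measure at least $c\sqrt\lambda$, and Logunov proved this for smooth metrics in \cite{L}. The statement involves no derivatives of the metric, so one may ask how much regularity it needs.

\vskip2mm
Our main result is that H\"older continuity is enough. Let $\alpha_n$ be the root in $[0,1)$ of the polynomial $(n-2)(n-3)\,t^2-2(n-1)^2\,t+n(n-3)$. Thus $\alpha_3=0$, $\alpha_4\approx 0.228$ and $\alpha_5=\frac13$.

\begin{Thm}\label{t:main}
If $g$ is of class $C^{0,\alpha}$ with $\alpha_n<\alpha\leq 1$, then there is $c>0$ such that every eigenfunction satisfies
\begin{equation}\label{e:yau}
 \cH^{n-1}(\{u=0\})\geq c\,\sqrt\lambda\, .
\end{equation}
\end{Thm}

Above dimension three, some restriction on $\alpha$ is necessary:

\begin{Thm}\label{t:false}
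For each $n\geq4$ there are $\alpha>0$ and a $C^{0,\alpha}$ metric on $S^n$ with eigenfunctions $u_j$ such that $\lambda_j\to\infty$ and
\begin{equation}\label{e:false}
 \cH^{n-1}(\{u_j=0\})<\lambda_j^{\gamma}\, ,
\end{equation}
where $\gamma=\frac13$ if $n=4$ and $\gamma=-\frac1{4n}$ if $n\geq5$. These metrics are residual in the $C^{0,\alpha}$ closure of the smooth metrics.
\end{Thm}

So Yau's lower bound holds for all H\"older metrics in dimension three, and in no higher dimension.

\vskip2mm
Behind Theorem \ref{t:main} is a local estimate, for which we find the exact exponent. Set
\begin{equation}
 \beta=\frac{1-\alpha}{1+\alpha}\, ,\qquad \kappa=1-(n-2)\,\beta\, ,
\end{equation}
so that $\kappa>0$ precisely when $\alpha>\frac{n-3}{n-1}$.

\begin{Thm}\label{t:local}
Let $\frac{n-3}{n-1}<\alpha\leq1$ and let $A$ be a symmetric matrix function on $B_7\subset\RR^n$ with $\Lambda^{-1}\leq A\leq\Lambda$ and $|A(x)-A(y)|\leq\Lambda|x-y|^\alpha$. If $\dv(A\nabla u)=0$ and $u(0)=0$, then
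\begin{equation}
 \cH^{n-1}(B_6\cap\{u=0\})\geq c\,(1+N)^\kappa\, ,\qquad N=\log\frac{\sup_{B_2}|u|}{\sup_{B_1}|u|}\, ,
\end{equation}
where $c>0$ depends only on $n$, $\alpha$ and $\Lambda$.
\end{Thm}

\begin{Thm}\label{t:sharp}
Let $n\geq4$, $0<\alpha<1$ and $\kappa'>\kappa$. There are smooth symmetric $A_j\to I$ in $C^{0,\alpha}(B_7)$ and solutions $u_j$ with $u_j(0)=0$, $N_j\to\infty$ and
\begin{equation}
 \cH^{n-1}(B_6\cap\{u_j=0\})\leq N_j^{\kappa'}\, .
\end{equation}
Hence there is no uniform local lower bound when $\alpha<\frac{n-3}{n-1}$.
\end{Thm}

For smooth metrics, Theorem \ref{t:local} removes any dependence on upper bounds for the curvature or on its derivatives:

\begin{Cor}\label{c:ricci}
If $M$ is smooth, with $\operatorname{Ric}\geq-r_0^{-2}$ and injectivity radius at least $r_0$, then
$\cH^{n-1}(\{u=0\})\geq c(n)\Vol(M)\sqrt\lambda$ whenever $\lambda\geq C(n)\,r_0^{-2}$.
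\end{Cor}

\vskip2mm
Before \cite{L}, the bound \eqr{e:yau} was known for surfaces, by Br\"uning, \cite{B}, and Yau, and for analytic metrics, by Donnelly and Fefferman, \cite{DF}. For smooth metrics, Sogge and Zelditch, \cite{SZ}, obtained $c\,\lambda^{\frac{7-3n}8}$, and Colding and Minicozzi, \cite{CM}, obtained $c\,\lambda^{\frac{3-n}4}$ by counting the balls of radius $\lambda^{-\frac12}$ on which $u$ has bounded doubling. We also count such balls, but we let $u$ determine their radii.

Logunov deduced \eqr{e:yau} from a uniform local bound conjectured by Nadirashvili. Li, Wang and Ying, \cite{LWY}, extended that bound to general smooth operators, with a weaker version for less regular ones; see also \cite{LY} for homogenization and for dimension two. For Euclidean harmonic functions, Logunov, Priya and Sartori, \cite{LPS}, improved it to $c_\eps N^{1-\eps}$, and Wang, \cite{W}, recently reached $c\,N$ by estimating moments of $\nabla\log|u|$. Both use analyticity. The case $\alpha=1$ of Theorem \ref{t:local} gives the linear bound for all Lipschitz coefficients. When $\alpha<1$, even unique continuation fails, \cite{Ma}.

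The upper bound in Yau's conjecture was recently disproved for smooth metrics in \cite{O}. Our examples share their outline with that paper: complex waves are placed under a prescribed envelope, the metric is corrected to make their sum an exact solution, and the eigenvalue is made simple. The envelopes, the oscillating metric and the correction used here are different.

\vskip1mm
For $n\geq4$ we have $\alpha_n<\frac{n-3}{n-1}$, so the global bound survives in a range where the local one fails. In these dimensions we do not determine whether $\alpha_n$ is optimal, nor whether a uniform local bound holds at $\alpha=\frac{n-3}{n-1}$.

\section{Counting good balls}

In this section, $u$ solves $\dv(A\nabla u)=0$ on $B_7\subset\RR^n$, where $A$ is symmetric and
\begin{equation}\label{e:A}
 \Lambda^{-1}\leq A\leq\Lambda\, ,\qquad |A(x)-A(y)|\leq\Lambda\left(|x-y|+\eta^\alpha|x-y|^\alpha\right)
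\end{equation}
for some $\alpha,\eta\in(0,1]$. This condition is preserved when a ball is magnified. We will take $\eta=1$ for Theorem \ref{t:local} and $\eta\approx\lambda^{-\frac12}$ for Theorem \ref{t:main}. Constants never depend on $u$ or $\eta$, and $\approx$ means comparable up to constants. We use the Harnack inequality and the interior $C^{1,\alpha'}$ estimates, $\alpha'<\alpha$, freely.

Let $Z=\{u=0\}\cap B_6$. We may assume that $Z$ has no interior, since otherwise its measure is infinite. Set
\begin{equation}
 h(x,r)=\log\sup_{B_r(x)}|u|\, .
\end{equation}

\vskip2mm
We begin by choosing a scale at each point. Call a ball \emph{simple} if either $u$ has no zero in it, or $0<\sup|\nabla u|\leq2\inf|\nabla u|$ on it. For $x\in B_6$, let $d(x)=6-|x|$ and let $\rho(x)$ be the supremum of the radii $r\leq d(x)/100$ for which $B_r(x)$ is simple, or zero if there are none. A ball inside a simple ball is simple, so $\rho$ is $1$-Lipschitz. The continuous function
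\begin{equation}
 U=|u|+\rho\,|\nabla u|
\end{equation}
vanishes exactly where $\rho$ does.

\begin{Lem}\label{l:Phi}
There is a locally Lipschitz function $\Phi$ on $\{\rho>0\}$ with $\log U\leq\Phi\leq\log U+C$ and $|\nabla\Phi|\leq C/\rho$.
\end{Lem}

\begin{proof}
We have $U\approx U(y)$ on $B_{\rho(y)/2}(y)$. For a simple ball of the first kind this follows from the Harnack inequality and the gradient estimate, and for the second kind it is immediate. Now set $e^{\Phi(x)}=\sup_y U(y)\,(1-4|x-y|/\rho(y))^+$.
\end{proof}

We put $\Phi=-\infty$ where $\rho=0$. By the gradient estimate, there is $C_0$ such that
\begin{equation}\label{e:Phih}
 \Phi\leq h(x,\ell)+C_0\ \text{ on }B_{\ell/2}(x),\ \text{ whenever }\rho(x)\leq\ell\leq d(x)\, .
\end{equation}

The next lemma finds a flat piece of the nodal set in a ball with bounded doubling.

\begin{Lem}\label{l:patch}
Let $B_{5\ell}(x)\subset B_6$ and write $h(s)=h(x,s\ell)$. Suppose that $u$ has a zero in $B_{\ell/2}(x)$ and
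\begin{equation}\label{e:good}
 \min\{h(2)-h(1),\,h(5)-h(4)\}\leq D\, .
\end{equation}
Then there is a ball $B$ of radius at least $c_D\ell$ such that $2B\subset B_{5\ell}(x)$ is simple and $\cH^{n-1}(B\cap Z)\geq c_D\,\ell^{n-1}$.
\end{Lem}

\begin{proof}
Take a sequence of counterexamples with $c_D\to0$. After rescaling, $\sup_{B_{a-1}}|u_j|=1$ and $\sup_{B_a}|u_j|\leq e^D$, where $a$ is $2$ or $5$. A subsequence converges in $C^1_{loc}(B_a)$ to a nonzero solution $v$ of an equation with H\"older coefficients, and $v$ has a zero. Choose a ball compactly contained in $B_a$ on which $v\neq0$ and whose boundary contains a zero $y$. Hopf's boundary point lemma, which holds for divergence form equations with H\"older coefficients (\cite{FG}, \cite{S}), gives $\nabla v(y)\neq0$. So for large $j$, a fixed ball about $y$ is simple for $u_j$, and in it the nodal sets are graphs converging to that of $v$. This is a contradiction.
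\end{proof}

For the balls where \eqr{e:good} fails, we use the following growth estimate, which is proved in Section \ref{s:growth}. For $H\geq1$, set
\begin{equation}
 E(H)=H\,\min\{1,\ \eta^{\beta-1}H^{-\beta}\}^{n-2}\geq H^\kappa\, .
\end{equation}

\begin{Pro}\label{p:growth}
There are $C_1\geq1$ and $c>0$ with the following property. Let $u$ be a solution on $B_5$, let $s\in[2,3]$, $0<\theta\leq1$, $H\geq1$, and suppose that $h(0,s+\theta)\leq h(0,s)+H$. If $\psi\geq0$ is Lipschitz on $B_{s+\theta}$, vanishes on $B_{1/2}$, and is at least $H$ wherever $\log|u|\geq h(0,s)-C_1H$, then
\begin{equation}
 \int_{B_{s+\theta}}|\nabla\psi|\geq c\,\theta^{n-1}E(H)\, .
\end{equation}
\end{Pro}

Fix $\nu\in(0,1]$, on which constants may now depend. Call a level $t$ \emph{admissible} if
\begin{equation}\label{e:adm}
 E(H)\geq H^\nu\quad\text{for }1\leq H\leq h(0,6)-t\, .
\end{equation}
When $\kappa>0$ and $\nu=\kappa$, every level is admissible. Fix an admissible $t$ and set $\Omega=\{\Phi>t\}$ and $\sigma=\frac{\nu}{2n}$. No constant will depend on $t$.

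\begin{Lem}\label{l:bad}
Let $B_{5\ell}(x)\subset B_6$ with $\rho(x)\leq\ell\leq1$, write $h(s)=h(x,s\ell)$, and assume that $h(1)\geq t-C_0$. Let $\bar h$ be $h(5)$ or $\infty$, and suppose that
\[
 G(s)=\min\{h(s)-h(1),\ \bar h-h(s)\}
\]
is at least $D$ on $[2,4]$, where $D$ is sufficiently large. Then there is $s\in[2,3]$ such that, with $G=G(s)$ and $\theta=c_1(G/D)^{-\sigma}$,
\begin{equation}\label{e:borel}
 h(s+2\theta)\leq h(s)+G/8\, ,
\end{equation}
and the set $S=\{y\in B_{(s+\theta)\ell}(x)\,:\,h(s)-G/8<\Phi(y)<h(s)\}$ lies in $\Omega$ and satisfies
\begin{equation}\label{e:gain}
 \int_S\frac1\rho\geq c\,\ell^{n-1}D^\nu\,(G/D)^{\nu/2}\, .
\end{equation}
The small constants $c_1$ and $c$ do not depend on $D$.
\end{Lem}

\begin{proof}
Let $\eps=1/(8C_1+8)$. As in Borel's growth lemma, we first find $s\in[2,3]$ with $h(s+2\theta(s))\leq h(s)+\eps G(s)$. If there is none, start from $s_0=2$ and, as long as $s_i\leq3$, choose $s_{i+1}\leq s_i+2\theta(s_i)$ with $h(s_{i+1})=h(s_i)+\eps G(s_i)$. At most $C$ of the numbers $G(s_i)$ lie in $[2^jD,2^{j+1}D)$, because the corresponding $h(s_i)$ are $\eps2^jD$-separated and lie in two intervals of length $2^jD$. Hence $\sum2\theta(s_i)\leq1$ if $c_1$ is small. The process then never stops and $h(s_i)\to\infty$, which is absurd.

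For this $s$, put $H=\eps G$ and
\[
 \psi=\min\{H,\ (\Phi-h(s)+G/8)^+\}\, .
\]
Since $h(s)-G/8\geq h(1)+7D/8$, we have $S\subset\Omega$, and $\psi=0$ on $B_{\ell/2}(x)$ by \eqr{e:Phih}. Also, $\psi$ vanishes near $\{\rho=0\}$, and $\psi=H$ wherever $\log|u|\geq h(s)-C_1H$. Finally, $1\leq H\leq G-C_0\leq h(0,6)-t$. Lemma \ref{l:Phi}, Proposition \ref{p:growth} and \eqr{e:adm} give $\int_S\rho^{-1}\geq c\,(\theta\ell)^{n-1}H^\nu$, which implies \eqr{e:gain}.
\end{proof}

We can now show that the balls satisfying \eqr{e:good} control all of the others.

\begin{Pro}\label{p:count}
For every admissible level,
\begin{equation}
 \int_{\Omega\cap B_5}\frac1\rho\leq C\left(\cH^{n-1}(Z)+1\right).
\end{equation}
\end{Pro}

\begin{proof}
We estimate $I=\int_\Omega d/\rho$. This is finite: $|u|+|\nabla u|$ is bounded below on $\Omega$, so by uniform continuity all balls of some fixed radius centered in $\Omega$ are simple.

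By Vitali's lemma, there are $x_i\in\Omega$, with $\rho_i=\rho(x_i)$ and $d_i=d(x_i)$, such that the balls $B_{\rho_i/50}(x_i)$ are disjoint and the balls $B_{\rho_i/10}(x_i)$ cover $\Omega$. Thus
\begin{equation}\label{e:I}
 I\leq C\sum_i d_i\,\rho_i^{n-1}\, .
\end{equation}
Put $\ell_i=4\rho_i$. By disjointness, the balls $B_{5\ell_i}(x_i)$ with $\ell_i$ in any one dyadic range have bounded overlap.

The indices with $\rho_i=d_i/100$ contribute at most $100\sum\rho_i^n\leq C$ to the sum. For the others, $B_{2\rho_i}(x_i)$ is not simple and so contains a zero. Call such an index \emph{good} if \eqr{e:good} holds for $x_i$ and $\ell_i$, and \emph{bad} otherwise.

For a good index, Lemma \ref{l:patch} gives a piece of $Z\cap B_{5\ell_i}(x_i)$ of measure at least $c_D\rho_i^{n-1}$ on which $c_D\rho_i\leq\rho\leq21\rho_i$. Each point lies in at most $C_D$ of these pieces. So the good indices contribute at most $C_D\,\cH^{n-1}(Z)$.

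For a bad index, apply Lemma \ref{l:bad} with $\bar h=h(5)$; its assumption on $h(1)$ follows from \eqr{e:Phih}. We get a number $G_i$ and a set $S_i\subset\Omega$ on which $d\approx d_i$. Let $J_j$ be the set of bad indices with $2^jD\leq G_i<2^{j+1}D$. If $y\in S_i$, then \eqr{e:borel} and the definition of $G$ give
\[
 h(y,\theta\ell_i)\leq h(s+2\theta)<\Phi(y)+G_i/4\, ,\qquad h(y,9\ell_i)\geq h(5)>\Phi(y)+G_i\, .
\]
For $i\in J_j$ it follows that
\begin{equation}
 h(y,c\,2^{-j\sigma}\ell_i)<\Phi(y)+2^jD<h(y,9\ell_i)\, .
\end{equation}
The middle term does not depend on $i$, and $h(y,\cdot)$ is monotone. So, given $y$ and $j$, the radius $\ell_i$ is confined to $C(1+j)$ dyadic ranges, and $y$ lies in at most $C(1+j)$ of the sets $S_i$ with $i\in J_j$. Summing \eqr{e:gain} gives
\begin{equation}
 \sum_{i\text{ bad}}d_i\,\rho_i^{n-1}\leq C\,D^{-\nu}\sum_{j\geq0}(1+j)\,2^{-j\nu/2}\,I\leq C\,D^{-\nu}I\, .
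\end{equation}
For a large fixed $D$, this is absorbed by the left side of \eqr{e:I}.
\end{proof}

\section{Estimates for the nodal set}

The theorems follow from Proposition \ref{p:count} once we bound $\int\rho^{-1}$ from below.

\begin{proof}
(of Theorem \ref{t:local}). We show, more generally, that if $u(0)=0$ and the level $t=h(0,1)$ is admissible, then
\begin{equation}\label{e:nad}
 \cH^{n-1}(Z)\geq c\,(1+N)^\nu\, .
\end{equation}
If $N$ is large, Lemma \ref{l:bad} with $x=0$, $\ell=1$, $\bar h=\infty$ and $D=N$ gives $\int_{\Omega\cap B_5}\rho^{-1}\geq cN^\nu$, and Proposition \ref{p:count} gives \eqr{e:nad}. For bounded $N$, use Lemma \ref{l:patch}. The theorem is the case $\eta=1$, $\nu=\kappa$.
\end{proof}

Now let $u$ be an eigenfunction and suppose that $k=\sqrt\lambda$ is large. In coordinates, $\dv(A\nabla u)+\lambda\omega u=0$, where $\omega=\sqrt{\det g}$ and $A=\omega g^{-1}$. By domain monotonicity of the first Dirichlet eigenvalue, $u$ has a zero in each ball of radius $C/k$. Put $r=a/k$ with $a$ small and fixed. On a ball $B_{8r}(x)$, the solution $w$ of the same equation with boundary values one satisfies $1\leq w\leq2$, and $|\nabla w|\leq C/r$ on $B_{7r}(x)$. The quotient solves
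\begin{equation}\label{e:quot}
 \dv\left(w^2A\,\nabla(u/w)\right)=0\, ,
\end{equation}
and after rescaling to $B_7$ this equation satisfies \eqr{e:A} with $\eta=r$.

\begin{proof}
(of Corollary \ref{c:ricci}). Take $\alpha=1-\frac1n$. By Anderson and Cheeger, \cite{AC}, each ball of radius $c(n)r_0$ has harmonic coordinates in which $\frac12\leq g\leq2$ and the $C^{0,\alpha}$ seminorm of $g$ is at most $C(n)r_0^{-\alpha}$. There are at least $c\Vol(M)k^n$ disjoint coordinate balls of radius $8r$ centered at zeros of $u$. Theorem \ref{t:local}, applied to \eqr{e:quot}, gives nodal measure at least $c\,k^{1-n}$ in each.
\end{proof}

For Theorem \ref{t:main} we need one more fact, which is also the main step toward Proposition \ref{p:growth}. Let $R$ be the constant from Lemma \ref{l:double} below and set
\[
 N(x,s)=h(x,Rs)-h(x,s)\, .
\]

\begin{Lem}\label{l:remez}
There are $c_0,c,C>0$ such that the following holds. Let $u$ solve an equation satisfying \eqr{e:A} on $B_{Rs}(x)$, where $Rs\leq1$. If $T\geq1$, $N(x,s)\leq T$ and $(\eta s)^{1-\beta}T^\beta\leq c_0$, then $\log|u|\geq h(x,s)-CT$ on a subset of $B_{3s}(x)$ of volume at least $c\,s^n$.
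\end{Lem}

\begin{proof}
(of Theorem \ref{t:main}). In any fixed eigenspace with $\lambda>0$, the volumes of $\{u>0\}$ and $\{u<0\}$ are bounded below, and the isoperimetric inequality applies. So we may assume that $k$ is large. We may also assume that $\alpha<1$. Normalize $u$ so that $\max|u|=1$ is attained at the center of a coordinate ball $B_2$. Define $\rho$, $U$ and $\Phi$ for $u$ as before, with the cap $d/100$ replaced by $r$. Lemma \ref{l:Phi} still holds. Put
\[
 L=k^{1+(n-1)\beta}\, ,\qquad \Omega=B_1\cap\{\Phi>-L\}\, .
\]
The assumption $\alpha>\alpha_n$ is equivalent to
\begin{equation}
 -\kappa\,\left(1+(n-1)\beta\right)<(n-2)(1-\beta)\, .
\end{equation}
Since $E(H)=\min\{H,\,H^\kappa r^{-(n-2)(1-\beta)}\}$, there is $\nu>0$ such that $E(H)\geq H^\nu$ for $1\leq H\leq2L$. Thus all levels $t\geq-2L$ are admissible for each quotient $u/w$.

On $B_r(x)$, the functions $\rho$ and $U$ for $u$ are comparable to those for $u/w$. To see this, suppose that $B_s(y)$, $s\leq r$, is simple for one of the two, say $f$, and that $B_{cs}(y)$ contains a zero. Then $|f|\leq4s|\nabla f(y)|$ on $B_s(y)$. By the interior estimates, $\nabla f$ is nearly constant on $B_{cs}(y)$, where also $|f|\leq4cs|\nabla f(y)|$. As $|\nabla w|\leq C/r$, the ball $B_{cs}(y)$ is simple for $fw^{\pm1}$ when $c$ is small. Proposition \ref{p:count} therefore gives, for $x\in\Omega$,
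\begin{equation}\label{e:wave}
 \int_{\Omega\cap B_r(x)}\frac1\rho\leq C\,\cH^{n-1}(B_{6r}(x)\cap\{u=0\})+C\,r^{n-1}\, .
\end{equation}
There is $y\in B_r(x)$ with $|u(y)|\geq c\,e^{-L}$. A zero $z$ nearest to $y$ lies within $Cr$ of it, and $h(z,r)\geq-L-C$ by the Harnack inequality. So \eqr{e:nad} applies at $z$, and the last term in \eqr{e:wave} is at most a constant times the nodal measure in $B_{Cr}(x)$. Summing over a maximal $r$-separated subset of $\Omega$ gives
\begin{equation}\label{e:global}
 \cH^{n-1}(\{u=0\})\geq c\int_\Omega\frac1\rho\, .
\end{equation}

If $\Omega$ fills half of $B_1$, then we are done because $\rho\leq r$. Otherwise $\psi=(\Phi+L)^+$ vanishes on half of $B_1$. The function $u(x)e^{kx_{n+1}}$ solves an equation of the form \eqr{e:A} in $n+1$ variables with $\eta=1$. Lemma \ref{l:remez} applies to it at the origin, with $s=c\,k^{-\beta}$ and $T=Rsk$. It shows that $\log|u|\geq-Ck\geq-L/2$ on a subset of $B_1$ of volume at least $c\,k^{-n\beta}$. By the Sobolev inequality,
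\[
 \int_\Omega\frac1\rho\geq c\int_{B_1}|\nabla\psi|\geq c\,\|\psi\|_{L^{\frac n{n-1}}(B_1)}\geq c\,L\,k^{-(n-1)\beta}=c\,k\, .
\]
Together with \eqr{e:global}, this proves the theorem.
\end{proof}

\subsection{Proof of the growth estimate}\label{s:growth}

We still owe the proofs of Lemma \ref{l:remez} and Proposition \ref{p:growth}. We use the Carleman estimate of Escauriaza and Vessella, \cite{EV}, in the form of Theorem 1.1 of \cite{NRT}. If $\tilde A$ is symmetric, uniformly elliptic and Lipschitz on $B_1$, then there is a Lipschitz weight $\varphi\approx|x|$ such that
\begin{equation}\label{e:carl}
 \tau^3\int\varphi^{-1-2\tau}f^2\leq C\int\varphi^{2-2\tau}\,(\dv\tilde A\nabla f)^2
\end{equation}
for all $\tau\geq C$ and $f\in C_c^\infty(B_1\setminus\{0\})$. All constants depend only on $n$ and the ellipticity and Lipschitz bounds.

The next lemma says that doubling propagates to smaller balls as long as it is not too large for the scale. The comparison with mollified coefficients is in the spirit of \cite{J}.

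\begin{Lem}\label{l:double}
There are $R\geq32$ and $C_2\geq1$ such that, for each $K\geq16$, there are $T_K\geq1$ and $c_K>0$ with the following property. If $u$ is a solution on $B_{Rr}(x)$, $Rr\leq1$, and
\[
 T\geq T_K\, ,\qquad N(x,r)\leq T\, ,\qquad(\eta r)^{1-\beta}T^\beta\leq c_K\, ,
\]
then $N(y,s)\leq C_2T$ for all $y\in B_r(x)$ and $r/K\leq s\leq r/16$.
\end{Lem}

\begin{proof}
Rescale $B_{Rr/2}(y)$ to $B_1$, so that now $\frac2{RK}\leq s\leq\frac1{8R}$. Put $\tau=2T$ and $\delta=\eps\,\tau^{-1/2}$, where $\eps$ is small depending on $K$. For small $c_K$, the hypothesis gives $(\eta Rr)^\alpha\leq\delta^{1-\alpha}$. Hence the mollification $\tilde A$ of $A$ at scale $\delta$ satisfies $|A-\tilde A|\leq C\delta$ and $|\nabla\tilde A|\leq C$, with $C$ independent of $R$ and $K$.

Let $f=\chi u$, where $\chi$ is one on $\frac s2\leq|x|\leq\frac14$ and is supported in $\frac s4\leq|x|\leq\frac12$. Then $\dv(A\nabla f)=\dv F_1+F_0$, where $F_1=uA\nabla\chi$ and $F_0=A\nabla u\cdot\nabla\chi$. Write $\|f\|$ for the $L^2$ norm of $\varphi^{-\tau}f$ and set $F=\|F_0\|+\|F_1\|$. Since $|\nabla\log\varphi|\leq C_K$ for $|x|\geq s/8$, testing with $\varphi^{-2\tau}f$ gives
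\begin{equation}\label{e:cacc}
 \|\nabla f\|\leq C_K\,(\tau\|f\|+F)\, .
\end{equation}
Let a subscript $*$ denote mollification at scale $\theta/\tau$. Then $\|f-f_*\|\leq C_K\theta\tau^{-1}\|\nabla f\|$, so we can fix $\theta=\theta(K)$ with $\|f\|\leq2\|f_*\|+F$. Next,
\[
 \dv(\tilde A\nabla f_*)=\dv\left[\tilde A\nabla f_*-(\tilde A\nabla f)_*\right]+\dv\left[(\tilde A-A)\nabla f+F_1\right]_*+(F_0)_*\, .
\]
As $\tilde A$ is Lipschitz, the first term is pointwise at most $C$ times the average of $|\nabla f|$ over a ball of radius $\theta/\tau$. So \eqr{e:carl} and \eqr{e:cacc} give
\[
 \tau^{3/2}\|f\|\leq C_K\,(\tau+\tau^2\delta)\,\|f\|+C_K\,\tau^{3/2}F\, .
\]
For small $\eps$ and large $T_K$, we conclude that $\|f\|\leq C_KF$.

Write $m(t)=\sup_{B_t}|u|$. By the interior estimates, the last inequality implies
\begin{equation}\label{e:three}
 m(t)\leq C_K\left[(C_3t/s)^\tau\,m(s)+(C_3t)^\tau\,m(1)\right]\quad\text{for }s\leq t\leq\tfrac18\, ,
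\end{equation}
where $C_3\geq3$ is independent of $R$ and $K$. Fix $R=4eC_3$ and require that $e^{T_K}\geq2C_K$. By hypothesis, $m(1)\leq e^Tm(4/R)$. Using \eqr{e:three} with $t=4/R$ and absorbing the last term gives $m(1)\leq s^{-\tau}m(s)$. Using it again with $t=Rs$ gives $m(Rs)\leq e^T(C_3R)^{2T}m(s)$.
\end{proof}

The halving step in the next proof follows Logunov and Malinnikova, \cite{LM}.

\begin{proof}
(of Lemma \ref{l:remez}). Fix an odd integer $b\geq\max\{R\sqrt n,6C_2\}$ with $b^{1-\beta}\geq C_2$. Then fix $m$ with $C_2(1-\frac12b^{-2n})^m\leq\frac14$ and put $K=b^{2m}$. Let $Q_0$ be a cube inscribed in $B_s(x)$, and divide each cube repeatedly into $b^n$ equal children. If $B_{r_Q}(x_Q)$ is the ball circumscribed about $Q$, write
\[
 h(Q)=h(x_Q,r_Q)\, ,\qquad N(Q)=N(x_Q,r_Q)\, ,\qquad\bar N(Q)=\max\{N(Q),T_K\}\, .
\]
For small $c_0$, the inequality $(\eta r_Q)^{1-\beta}\bar N(Q)^\beta\leq c_K$ holds for $Q_0$. By Lemma \ref{l:double} and the choice of $b$, it passes from each cube to its children. So if $q$ is at most $2m$ generations below $Q$, then
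\begin{equation}\label{e:desc}
 \bar N(q)\leq C_2\bar N(Q)\, ,\qquad h(q)\geq h(Q)-C\bar N(Q)\, ,
\end{equation}
where the second inequality applies Lemma \ref{l:double} at boundedly many radii about $x_q$.

Let $q'$ be the central child of a cube $q$. We claim that some grandchild $q''$ of $q$ has $N(q'')\leq3N(q')/b$. Let $N'$ be the least value of $N$ on the grandchildren. From any point of $q$, we can increase $\log|u|$ by $N'$ by moving at most $(R+1)r_{q'}/b$. Start at a maximum point of $|u|$ on the closed ball circumscribed about $q'$ and make $(b-1)/2$ such moves. They stay in $B_{Rr_{q'}}(x_{q'})\subset q$, so $N(q')\geq bN'/3$, as claimed.

Fix $Q$. For $q$ at most $2m$ generations below $Q$, let $N^*(q)$ be the maximum of $\bar N$ over $q$ and its descendants within these $2m$ generations, and let $e(q)=(N^*(q)-C_2T_K)^+$. Passing to a grandchild never increases $e$. By the claim and \eqr{e:desc}, one grandchild has $e(q'')\leq e(q)/2$. Hence the average of $\bar N$ over the $2m$-th generation below $Q$ is at most
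\[
 (1-\tfrac12b^{-2n})^m\,C_2\bar N(Q)+C_2T_K\, ,
\]
which is at most $\frac12\bar N(Q)$ if $\bar N(Q)\geq4C_2T_K$.

Choose a point of $Q_0$ at random, let $Q_j$ be the cube of generation $2mj$ containing it, and stop as soon as $\bar N(Q_j)<4C_2T_K$. The sum of the $\bar N(Q_j)$ before stopping has expectation at most $2\bar N(Q_0)\leq CT$. By Chebyshev's inequality and \eqr{e:desc}, half of $Q_0$ is covered by cubes $q$ with $N(q)\leq C$ and $h(q)\geq h(Q_0)-CT$. For each of them, the gradient estimate gives $|u|\geq\frac12e^{h(q)}$ on a fixed fraction of $B_{2r_q}(x_q)$. Vitali's lemma completes the proof.
\end{proof}

\begin{proof}
(of Proposition \ref{p:growth}). Divide $[s,s+\theta]$ into equal intervals of length $2Rr$, where $r$ is a small multiple of $\theta\min\{1,\eta^{\beta-1}H^{-\beta}\}$. On at least half of them, $h(0,\cdot)$ increases by at most
\[
 T=\max\{1,\,4RrH/\theta\}\leq H\, .
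\]
The choice of $r$ ensures that $(\eta r)^{1-\beta}T^\beta\leq c_0$. Let $t$ be the midpoint of such an interval, and let $x\in\partial B_t$ be a maximum point of $|u|$ on $\overline{B_t}$. Then $N(x,r)\leq T$. By Lemma \ref{l:remez}, if $C_1$ is large, $\psi\geq H$ on a fixed fraction of $B_{3r}(x)$. With $p=\frac{n-1}{n-2}$, the H\"older and Sobolev inequalities on spheres give
\[
 c\,Hr^n\leq\int_{B_{3r}(x)}\psi\leq Cr\int_{t-3r}^{t+3r}\|\psi\|_{L^p(\partial B_{t'})}\,dt'\leq Cr\int_{B_{t+3r}\setminus B_{t-3r}}(|\nabla\psi|+\psi)\, .
\]
There are at least $c\,\theta/r$ of these disjoint shells, so $\int_{B_{s+\theta}}(|\nabla\psi|+\psi)\geq c\,\theta Hr^{n-2}$. Since $\psi$ vanishes on $B_{1/2}$, the Poincar\'e inequality removes the term $\psi$.
\end{proof}

\section{Making small nodal sets}

In both examples, $u$ has one sign on most of the space and is exponentially large in thin tubes. We first build an approximate solution and then change the metric to make it exact.

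All objects now depend on a large parameter, and constants do not. From here on, $\rho$ is a positive $\frac12$-Lipschitz function on a complete smooth manifold $(M,g)$, with $\lambda\rho^2\leq1$. We assume that the balls $B_{\rho(x)}(x)$, rescaled to unit size, have uniformly bounded geometry to all orders. We write $f=\cO(F)$ if $\rho^j|\nabla^jf|\leq C_jF$ for every $j\geq0$. On vector fields, $\Delta$ is the nonpositive Hodge Laplacian, so it commutes with $\dv$.

\begin{Lem}\label{l:correct}
Fix $m$. Suppose that $v$ is smooth, $W=\sum_{j=0}^m\rho^j|\nabla^{j+1}v|$ is positive, and
\begin{equation}\label{e:quasi}
 \nabla v=\cO(W)\, ,\qquad\Delta v+\lambda v=\dv Y\, ,\qquad Y=\cO(\delta W)\, .
\end{equation}
If $\delta$ is small, then there are a function $u=v+\cO(\delta\rho W)$ and a smooth metric $\tilde g=g+\cO(\delta)$ with $\Delta_{\tilde g}u+\lambda u=0$. Moreover, $u=v$ where $|\nabla v|\geq W/2$, and each level set of $u$ has measure at most $C\rho(x)^{n-1}$ in $B_{\rho(x)}(x)$.
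\end{Lem}

\begin{proof}
Since $|\nabla W|\leq CW/\rho$, we have $W\approx W(x)$ on $B_{\rho(x)}(x)$. The fraction of this ball occupied by $G_\eps=\{|\nabla v|<\eps W\}$ tends to zero uniformly as $\eps\to0$. This follows by compactness, since a smooth limit of the rescaled fields $\nabla v/W(x)$ has nowhere vanishing $m$-jet, so its zero set has measure zero.

Let $G$ be a bounded smooth open subset of $G_\eps$, and suppose that $(\Delta+\lambda)F=Y$ in $G$ with $F=0$ on $\partial G$. Extend $F$ by zero. By the Bochner formula and Kato's inequality, $\Delta|F|\geq-C\rho^{-2}|F|-|Y|$ weakly. The mean value inequality gives
\[
 |F(x)|\leq o_\eps(1)\sup_{B_{\rho(x)}(x)}|F|+C\,\delta\rho(x)^2\,W(x)\, .
\]
Fix $\eps$ small and evaluate at a maximum point of $|F|/(\rho^2W)$ to get $|F|\leq C\delta\rho^2W$. The same argument gives uniqueness, so $F$ exists by the Fredholm alternative. By exhaustion and interior estimates, we obtain a solution on $G_\eps$ with $F=\cO(\delta\rho^2W)$ on $G_{\eps/2}$.

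Choose a cutoff $\chi=\cO(1)$ that is one on $G_{\eps/4}$ and is supported in $G_{\eps/2}$. Set
\[
 u=v-\dv(\chi F)\, ,\qquad X=Y-(\Delta+\lambda)(\chi F)\, .
\]
Then $\Delta u+\lambda u=\dv X$ and $X=\cO(\delta W)$. Since $X$ vanishes on $G_{\eps/4}$, we have $|\nabla u|\geq cW$ on its support. Let $e=\nabla u/|\nabla u|$, $\xi=X/|\nabla u|$ and
\[
 P=I-\xi\otimes e-e\otimes\xi+\langle\xi,e\rangle\,e\otimes e+t\,(I-e\otimes e)\, .
\]
The implicit function theorem gives $t=\cO(\delta)$ with $\det P=1$, and $P=I$ off the support of $X$. As $P\nabla u=\nabla u-X$, the metric $\tilde g=g(P^{-1}\cdot,\cdot)$, which has the same volume form as $g$, is the one we want.

Finally, work in normal coordinates on a ball of radius $c\rho$. There are $j$ with $1\leq j\leq m+1$ and a cap of directions $e$ of fixed size such that $\partial_e^ju\neq0$ on the ball. So each level set is rectifiable and, by Rolle's theorem, meets every line in these directions at most $j$ times. The area formula for $n$ such projections gives the last claim.
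\end{proof}

To check \eqr{e:quasi} for a sum of waves, we use the following fact. If at most $m-1$ vectors $\zeta_i\in\mathbf{C}^n$ are bounded, and are bounded away from zero and from each other, then
\begin{equation}\label{e:vdm}
 \sum_{j=3}^{m+1}\Big|\sum_ia_i\,\zeta_i^{\otimes j}\Big|\geq c\,\max_i|a_i|\, .
\end{equation}
Indeed, there is a polynomial with bounded coefficients, and with terms only of these degrees, that is one at a given $\zeta_i$ and zero at the others.

The tubes are shaped by the function $p$ that is zero on $(-\infty,1]$, is one on $[2,\infty)$, and has $p'(t)=c\exp\left(-\frac1{(t-1)(2-t)}\right)$ in between. For all $j\geq1$ and $\theta,\eps\in(0,1)$,
\begin{equation}\label{e:p}
 |p^{(j)}|\leq C_{j,\theta}\,(p')^{1-\theta}\leq C_{j,\theta}\,\eps^{-\theta}(p'+\eps)\, .
\end{equation}

\subsection{Sharpness of the local bound}

A single tube is enough here. To make it as thin as Theorem \ref{t:local} allows, we let the metric oscillate on a scale $\ell$ that is much longer than the wavelength of $u$.

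\begin{proof}
(of Theorem \ref{t:sharp}). Fix a small $\sigma>0$, let $N\to\infty$, and set
\[
 \delta=N^{-\frac\alpha{1+\alpha}}\, ,\qquad\ell=N^{-\frac1{1+\alpha}+2\sigma}\, ,\qquad\eps=N^{-\beta+4\sigma}\, .
\]
Write $x=(x',x_n)\in\RR^n$ and define
\[
 \phi=N\left(x_n-20\,p(|x'|/\eps)\right),\qquad\mu=|\nabla\phi|\, ,\qquad\nn=\nabla\phi/\mu\, ,\qquad\rho=1/\mu\, .
\]
Then $N\leq\mu\leq CN/\eps$, and \eqr{e:p} gives
\begin{equation}\label{e:slow1}
 |\nabla^{j+1}\phi|\leq C_j\,\mu\,(N^\sigma/\eps)^j=C_j\,\mu\,(N^{-\sigma}\delta/\ell)^j\, .
\end{equation}

\emph{The metric.} The vector $\nn$ lies in a hemisphere and $n\geq4$. So there are four orthonormal trace-free symmetric forms $E_0,E_0',E_1,E_1'$ that annihilate $\nn$ and depend smoothly on it. Extend the index with period two. Let $\chi\geq0$ be a smooth function supported in $(-1,1)$ whose integer translates sum to one, let $g_0$ be the Euclidean metric, and put
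\[
 g=g_0+\delta\sum_i\chi(\log_2\mu-i)\left[\cos\Big(\frac\phi{2^i\ell}\Big)E_i+\sin\Big(\frac\phi{2^i\ell}\Big)E_i'\right].
\]
By \eqr{e:slow1}, $|\nabla^j(g-g_0)|\leq C_j\delta\ell^{-j}$. Thus $\|g-g_0\|_{C^{0,\alpha}}\leq C\delta\ell^{-\alpha}\to0$. The gradient of $\phi$ is the same for $g$ and $g_0$, and
\begin{equation}
 \operatorname{Hess}_g\phi=\tfrac12\,\mathcal L_{\nabla\phi}\,g=\frac{\mu\delta}\ell\,\left(T+o(1)\right),
\end{equation}
where $T$ comes from differentiating the sines and cosines. It is trace-free, annihilates $\nn$, and has $|T|\approx1$. So $T(\tau,\tau)\geq c$ for all $\tau$ in a cap of fixed size in the unit sphere of $\nn^\perp$.

\emph{The waves.} Fix a point $q$ and such a $\tau$ at $q$. Let $y$ be $g$-normal coordinates at $q$ divided by $\ell$, with first axis $\tau$ and last axis $\nn$. In them the rescaled metric is $I+O(\delta)$ in every $C^j$. With $\omega=\mu(q)\ell$, we have $\omega\delta\geq N^{2\sigma}$ and
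\[
 \phi=\phi(q)+\omega\,(y_n+\delta f)\, ,
\]
where $f=O(|y|^2)$ is bounded in every $C^j$ and $(f_{11}+f_{nn})(0)\geq c$. Put $z=y_n+iy_1$ and $\bar\partial=\partial_n+i\partial_1$. Choose $a\in\mathbf{C}$ so that $\re(az^2)$ is the trace-free part of the quadratic Taylor polynomial $f_2$ restricted to the $z$-plane. For large $C$, the polynomial $S_2=az^2-C\sum_{1<j<n}y_j^2$ satisfies $\bar\partial S_2=0$ and $\re S_2\leq f_2-c|y|^2$.

Fix an integer $J\geq6/\sigma$. We look for
\[
 b_q=e^{\phi(q)+\omega(z+\delta S)}\, ,\qquad S=S_2+y_nS'\, ,
\]
where $S'$ is a polynomial of degree less than $J$. For bounded $S'$, in the rescaled metric,
\begin{equation}\label{e:eik}
 \frac{\Delta b_q}{\omega^2\delta\,b_q}=2\bar\partial(y_nS')+\delta^{-1}\langle dz,dz\rangle+O(\delta)\, .
\end{equation}
The middle term is $O(|y|^2)$ and bounded in every $C^j$. The last term is $O(\delta)$ together with its derivatives in $y$ and $S'$. The map $S'\mapsto\bar\partial(y_nS')$ preserves degree and is injective, hence invertible. By the contraction principle, we can choose $S'$ so that \eqr{e:eik} is $O(|y|^J)$, and then $S=S_2+O(|y|^3+\delta|y|)$. Similarly, for a bounded polynomial vector field $e$,
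\[
 \Delta(b_qe)=(\Delta b_q)\,e+\omega\,b_q\left(2\bar\partial e+O(\delta)\right),
\]
and we can make the last bracket $O(|y|^J)$ with $e=\partial_n+O(\delta)$.

Return to the original scale, with $e$ rescaled to have length $1+o(1)$, and set $V_q=\rho(q)\,b_q\,e$ and $r=\ell N^{-\sigma/2}$. On any fixed multiple of $B_r(q)$,
\begin{gather}
 \Delta V_q=\cO(N^{-3}\mu\,|b_q|)\, ,\qquad\rho^j\nabla^j\dv V_q=\left((\nn+i\tau)^{\otimes j}+o(1)\right)b_q\, ,\label{e:beam}\\
 -C|y|^2-o(N^{-\sigma})\leq\frac{\log|b_q|-\phi}{\omega\delta}\leq-c|y|^2+o(N^{-\sigma})\, .\label{e:gauss}
\end{gather}

\emph{The sum.} Let $q$ run over $r\mathbf{Z}^n$, and let $\chi_q$ be a standard cutoff that is one on $B_{Kr}(q)$ and is supported in $B_{2Kr}(q)$. Put $b=\max_q|\chi_qb_q|$. By \eqr{e:gauss}, $\log b=\phi+o(N)$. Comparing with the wave at the nearest lattice point shows that, for a large fixed $K$, we have $|b_q|\leq e^{-N^\sigma}b$ on the support of $\nabla\chi_q$. Each support meets boundedly many others. So we can choose the $\tau_q$ one at a time, keeping the vectors $\pm\tau_q$ of overlapping supports a fixed distance apart. Set
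\[
 V=\re\sum_q\chi_qV_q\, ,\qquad v=\dv V\, ,\qquad Y=\Delta V\, .
\]
For large fixed $m$, \eqr{e:beam} and \eqr{e:vdm} give $v=\cO(b)$, $W\approx\mu b$ and $Y=\cO(N^{-3}W)$. Lemma \ref{l:correct}, with $\lambda=0$, gives a function $u$ that is harmonic for a metric $\tilde g$. Since $\mu\leq N^2$, we have $\tilde g-g\to0$ in $C^1$, so $\tilde g\to g_0$ in $C^{0,\alpha}$.

We have $u=\cO(b)$ and, by interpolation, $\sup_{B_{\rho(x)}(x)}|u|\geq c\,b(x)$. Choose $x_0\in B_{1/N}$ with $\log|u(x_0)|=o(N)$ and consider $u-u(x_0)$. Its supremum on $B_s(x_0)$ is $e^{sN+o(N)}$ for $s=1,2$. Its zeros in $B_6(x_0)$ lie in the tube $|x'|\leq2\eps$, because $\phi\leq-13N$ on the rest of that ball. By Lemma \ref{l:correct}, their measure is at most
\[
 C\int_{|x'|\leq3\eps,\ |x_n|\leq7}\mu\leq C\,N\eps^{n-2}=C\,N^{\kappa+4(n-2)\sigma}\, .
\]
Since $\sigma$ is arbitrarily small, the theorem follows.
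\end{proof}

\subsection{Failure of the global bound}

An eigenfunction must vanish somewhere in every ball of radius $C/\sqrt\lambda$. We meet this requirement with many thin tubes, all issuing from one small ball.

\begin{Pro}\label{p:step}
Given $n\geq4$, there is $\alpha>0$ such that the following holds for every smooth metric $g$ on $S^n$. For large $\lambda$, there is a smooth metric $\tilde g$ with an eigenfunction $u$ of eigenvalue $\lambda$, such that $u$ and all functions sufficiently close to it in $C^\infty$ have nodal measure less than $\frac12\lambda^\gamma$. Moreover, $\tilde g\to g$ in $C^{0,\alpha}$ as $\lambda\to\infty$.
\end{Pro}

\begin{proof}
Constants may depend on $g$, but exponents depend only on $n$. Take $(a,b)=(\frac{13}4,\frac54)$ if $n=4$, and $(a,b)=(n-\frac65,2-\frac1n)$ if $n\geq5$. With $k=\sqrt\lambda$ and $\sigma=\frac1{10n^2}$, set
\[
 N=k^a\, ,\quad s=k^{-b}\, ,\quad\delta=k^{-\sigma}\, ,\quad\eps=k^{3\sigma}/N\, ,\quad r_1=k^{3\sigma-1}\, .
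\]

\emph{The envelope.} Write $S^n=\RR^n\cup\{\infty\}$ by stereographic projection. Let $\Theta$ be a maximal $s$-separated subset of $S^{n-1}$ and put $\vartheta(x)=\dist(x/|x|,\Theta)$. Fix an even integer $l>1+n/\sigma$, let $L=4l\log k$, and define
\[
 \phi=N\left[L-\log\left(1+(|x|/r_1)^l\right)-2L\,p(|x|/r_1)\,p(\vartheta/\eps)\right],\qquad\mu=\sqrt{\lambda+|\nabla\phi|^2}\, .
\]
Then $\phi\geq2N$ on the \emph{core} $\{|x|\leq r_1\}\cup\{\vartheta\leq\eps,\ |x|\leq2/s\}$, while
\begin{equation}\label{e:tubes}
 \{\phi\geq-3N\}\subset\{|x|\leq2r_1\}\cup\{\vartheta\leq2\eps,\ |x|\leq k^4\}\, .
\end{equation}
We claim that, with respect to $g$,
\begin{equation}\label{e:slow2}
 |\nabla^{j+1}\phi|\leq C_j\,\mu\,(\delta^2\mu)^j\, .
\end{equation}
For $|x|\geq r_1/2$, use the cylindrical coordinates $(\log|x|,x/|x|)$. The radial derivative of $\phi$ is at most $-cN$. Together with \eqr{e:p}, this bounds the derivatives of order $j+1$ by $C_j(k^\sigma/\eps)^j=C_j(\delta^2N)^j$ times the gradient. On unit balls of the cylinder, $g$ is a constant multiple of a uniformly smooth metric, so \eqr{e:slow2} follows. For $|x|\leq r_1$, define $r_2$ by $Nr_2^{l-1}=kr_1^l$. Then $\mu\approx Nr_1^{-l}(|x|+r_2)^{l-1}$ and $|\nabla^{j+1}\phi|\leq C_j\mu\,r_2^{-j}$. The choice of $l$ gives $r_2^{-1}\leq\delta^2k$, proving the claim.

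Set $\rho=\max\{1/\mu,\,k^{-4n}\}$. This is $C\delta^2$-Lipschitz on $S^n$ and equals $1/\mu$ where $|x|\leq k^5$.

\emph{The waves.} Cover $\{\phi\geq-2N\}$ by balls of radius $\rho(q)/\delta$, centered at points $q$ of this set, so that each doubled ball meets boundedly many others. The doubled balls lie in $\{\phi\geq-3N\}$. Let $\chi_q$ be a standard cutoff that is one on the ball and is supported in its double. Choose $\xi_q\perp\nabla\phi(q)$ with $|\xi_q|=\mu(q)$, keeping the directions $\pm\xi_q$ of overlapping balls a fixed distance apart. With $y$ denoting normal coordinates at $q$, put
\[
 V=\re\sum_q\chi_q\,e^{\phi+i\xi_q\cdot y}\,\frac{\xi_q}{i|\xi_q|^2}\, ,\qquad v_1=\dv V\, ,\qquad Y_1=(\Delta+\lambda)V\, .
\]
Since $(\nabla\phi(q)+i\xi_q)^2=-\lambda$, \eqr{e:slow2} and \eqr{e:vdm} give, for large fixed $m$,
\begin{equation}\label{e:v1}
 v_1=\cO(e^\phi)\, ,\qquad Y_1=\cO(\delta e^\phi/\rho)\, ,\qquad\sum_{j=3}^{m+1}\rho^j|\nabla^jv_1|\geq c\,e^\phi\ \text{ on }\{\phi\geq-2N\}\, .
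\end{equation}

\emph{The background.} Next we build a solution that is close to one except near some poles in the core. Let $\{x_i\}$ be a maximal $10s$-separated subset of the rays $\{t\theta:\theta\in\Theta,\ 0\leq t\leq1/s\}$. It is $Cs$-dense in $S^n$. Note that $\lambda s^2\to0$. Let $\Gamma_i$ be the Dirichlet Green's function of $-\Delta-\lambda$ on $B_{2s}(x_i)$ with pole $x_i$, cut off between the radii $s/2$ and $s$. Then $(\Delta+\lambda)\Gamma_i=f_i-\delta_{x_i}$, where $|\nabla^jf_i|\leq C_js^{-n-j}$ and $\int f_i=1+o(1)$.

For smooth $\zeta$, the Poincar\'e inequality on the balls $B_{Cs}(x_i)$ gives
\[
 \|\zeta\|_{L^1}\leq Cs\,\|\nabla\zeta\|_{L^1}+Cs^n\sum_i\Big|\int f_i\zeta\Big|\, .
\]
Insert the standard inequality $\|\nabla\zeta\|_{L^1}\leq C(t\|\Delta\zeta\|_{L^1}+t^{-1}\|\zeta\|_{L^1})$, with $t$ a large multiple of $s$. After absorbing terms,
\[
 \|\zeta\|_{L^1}\leq Cs^2\,\|(\Delta+\lambda)\zeta\|_{L^1}+Cs^n\sum_i\Big|\int f_i\zeta\Big|\, .
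\]
The Hahn--Banach theorem, applied to $\zeta\mapsto-\lambda\int\zeta$, now gives a function $z$ and numbers $c_i$ with
\[
 (\Delta+\lambda)(1+z)=\sum c_if_i\, ,\qquad|z|\leq C\lambda s^2\, ,\qquad|c_i|\leq C\lambda s^n\, .
\]
By interior estimates, $|\nabla^jz|\leq C_j\lambda s^{2-j}$. The function $w=1+z-\sum c_i\Gamma_i$ solves $\Delta w=-\lambda w$ away from the poles. If $d$ is the distance to the nearest pole $x_i$, then
\begin{equation}\label{e:w}
 |\nabla^j(w-1)|\leq C_j\left(\lambda s^{2-j}+|c_i|\,d^{2-n-j}\right),\qquad|\nabla^2w|\geq c\left(\lambda+|c_i|\,d^{-n}\right).
\end{equation}
For the lower bound, note that if $|c_i|d^{-n}$ exceeds a large multiple of $\lambda$, then $d/s$ is small and the Hessian of $c_i\Gamma_i$ dominates. Otherwise $w\geq\frac12$ and $|\Delta w|\geq\lambda/2$.

Cut $w$ off in coordinate balls of radius $k^{-4n}$ about the poles. Then subtract a multiple of a bump function in $\{|x|<r_1/2\}$ to get a smooth function $v_0$ with mean zero. The function $(\Delta+\lambda)v_0$ has mean zero and is supported in these balls. It equals $\dv Y_0$ for a field $Y_0$ supported in the core. Indeed, translating each small piece of this density along its ray to the origin changes it by such a divergence, and what remains has mean zero in a ball. Each derivative of $v_0$ and $Y_0$ is bounded by a power of $k$.

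\emph{The correction.} We check \eqr{e:quasi} for $v=v_0+v_1$ and $Y=Y_0+Y_1$. Where $\phi\geq N$, the terms $v_0$ and $Y_0$ are negligible and \eqr{e:v1} suffices. Where $\phi<N$, we have $v_0=w$ and $Y_0=0$. There we also have $\rho/d\to0$ uniformly, since $\phi(x_i)\geq2N$ and $\phi$ changes by a bounded amount on any fixed multiple of $B_{\rho(x_i)}(x_i)$. Put $W_0=|\nabla w|+\rho|\nabla^2w|$. By \eqr{e:w}, $W_0\geq c\lambda\rho$ and $\rho^j|\nabla^{j+1}w|=o(W_0)$ for $j\geq2$. Looking separately at the derivatives of order at most two and at the others gives
\[
 W\geq W_0-Ce^\phi/\rho\, ,\qquad W\geq c\,e^\phi/\rho-o(W_0)\, .
\]
(When $\phi<-2N$, the second inequality is trivial because $e^\phi/\rho=o(W_0)$.) Hence $W\approx W_0+e^\phi/\rho$, and \eqr{e:quasi} holds. Lemma \ref{l:correct} gives $u$ and $\tilde g$, and $\|\tilde g-g\|_{C^{0,\alpha}}\leq C\delta k^{4n\alpha}\to0$ for $\alpha=\frac\sigma{8n}$.

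\emph{The nodal set.} By Lemma \ref{l:correct} and \eqr{e:tubes}, the nodal measure in $\{\phi\geq-N\}$ is at most
\begin{equation}\label{e:cost}
 C\int_{\{\phi\geq-2N\}}\mu\leq C\,N\log k\,\left(r_1^{n-1}+s^{1-n}\eps^{n-2}\right).
\end{equation}
Now consider $\{\phi<-N/2\}$. Where $|c_i|d^{2-n}$ is at most a small constant $c'$, we have $w\geq\frac12$ and $u=w+o(1)>0$. The remaining points lie in the balls $B_{s_i}(x_i)$, where
\[
 s_i=(|c_i|/c')^{\frac1{n-2}}\leq C\,r_0\, ,\qquad r_0=(\lambda s^n)^{\frac1{n-2}}=o(s)\, .
\]
On these punctured balls, $|\partial_dw|\approx|\nabla w|\approx|c_i|d^{1-n}\geq c'/d$. So on their part in $\{\phi<-N/2\}$ we have $|\nabla v|\geq W/2$, and $u-w=v_1$ is exponentially small in $C^1$. The zeros of $u$ in $B_{s_i}(x_i)\cap\{\phi<-N\}$ are zeros of $w+p(-2\phi/N)(u-w)$. The radial derivative of this function is nonzero and comparable to its gradient. So these zeros lie on a radial graph of measure at most $Cr_0^{n-1}$. Summing over the poles gives $Cs^{-n}r_0^{n-1}=C\lambda r_0$.

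Adding this to \eqr{e:cost}, the nodal measure is at most $Ck^{e+3n\sigma}$, where
\[
 e=\max\left\{a+1-n,\ \ b(n-1)-a(n-3),\ \ 2+\frac{2-nb}{n-2}\right\}.
\]
We have $e=\frac12$ for $n=4$ and $e\leq-\frac1n$ for $n\geq5$. In both cases $e+3n\sigma<2\gamma$. The same estimates apply to any function close enough to $u$ in $C^{m+2}$.
\end{proof}

It remains to find a single metric that works for infinitely many eigenvalues.

\begin{proof}
(of Theorem \ref{t:false}). Take $\tilde g$, $u$ and $\lambda$ from Proposition \ref{p:step}. We first make $\lambda$ simple without changing $u$. Suppose that $w$ lies in the same eigenspace and is not a multiple of $u$.

We claim that $\nabla u$ and $\nabla w$ are independent somewhere. If not, then $w=f(u)$ near a component of a regular nonzero level set of $u$. That component and the nearby ones bound domains in $S^n$. So the divergence-free field $u\nabla w-w\nabla u=(uf'-f)\nabla u$ has no flux through them. Thus $w$ is locally a multiple of $u$, which contradicts unique continuation for the smooth metric $\tilde g$.

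We can therefore choose a smooth trace-free symmetric $P$ with $P\nabla u=0$ and $\int\langle P\nabla w,\nabla w\rangle\neq0$. For the metrics $\tilde g(e^{-tP}\cdot,\cdot)$, the function $u$ is still an eigenfunction with eigenvalue $\lambda$. By first order perturbation theory, the multiplicity drops for small $t\neq0$. After finitely many such steps, $\lambda$ is simple.

Uhlenbeck proved in \cite{U} that, for large $l$, zero is a regular value of all nonconstant eigenfunctions of a generic $C^l$ metric. Perturb to such a metric. The simple eigenfunction changes little in $C^{m+2}$, so \eqr{e:false} holds for it. This inequality now persists under small $C^{0,\alpha}$ changes of the metric. Indeed, the simple eigenvalue varies continuously, its eigenfunction varies continuously in $L^2$ and hence in $C^1$ by the Schauder estimates, and the measure of a regular nodal set is continuous under $C^1$ convergence.

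Thus, for each $j$, the metrics with an eigenfunction satisfying \eqr{e:false} and $\lambda>j$ contain an open dense subset of the $C^{0,\alpha}$ closure of the smooth metrics. Baire's theorem completes the proof.
\end{proof}

\end{document}
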